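\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\ff}{\mathsf{f}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\dist}{dist}

\newtheorem{mainthm}{Main Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rmk}{Remark}

\begin{document}

\title{Embedded Constant Mean Curvature Hypersurfaces in $\Sph^{n+1}$\\ by Gluing Spheres near Any Stationary Varifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
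\maketitle

\begin{abstract}
Butscher constructed constant mean curvature (CMC) hypersurfaces in $\Sph^{n+1}$ from spheres placed along a balanced network of geodesics, under a rank hypothesis on the network. It is shown here that if the network may be replaced by a nearby one, then no such hypothesis is needed and the hypersurfaces can be made embedded. In fact, every connected support of a stationary varifold, of any dimension, is the Hausdorff limit of closed embedded CMC hypersurfaces without symmetries, one for each large value of the mean curvature. If the network is kept fixed, then the rank hypothesis can be weakened but cannot be removed: spheres cannot be glued along two great circles that cross at an oblique angle.
\end{abstract}

\section{Introduction}

\paragraph{Hypersurfaces built from spheres.}
A geodesic sphere of radius $\alpha\in(0,\pi/2)$ in $\Sph^{n+1}$ has mean curvature $n\cot\alpha$. Throughout this paper $n\ge2$, and the mean curvature is the sum of the principal curvatures. Following Kapouleas \cite{kap}, one can try to produce further CMC hypersurfaces by joining many such spheres with small necks. Each neck pulls on the two spheres that it joins, and the flux formula of Korevaar, Kusner and Solomon \cite{kks} requires these forces to cancel on every sphere. The Euclidean constructions, including the more recent ones in \cite{bk,traizet}, also assume that the configuration is flexible or non-degenerate.

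Butscher \cite{but} carried out this construction in $\Sph^{n+1}$ for chains of spheres along a network of geodesics. His main theorem assumes that the network is balanced and that the derivative of the balancing map has full rank. The second assumption is restrictive. He observes that it fails for two great circles crossing obliquely, and he verifies it for a few networks, among them an example without symmetries that is outlined for $n=2$. The chains may wind around the sphere, and the result is embedded only if the initial configuration happens to be.

A closely related problem is to decide which sets are limits of CMC hypersurfaces whose mean curvature tends to infinity. Mahmoudi, Mazzeo and Pacard \cite{mmp} showed that a non-degenerate minimal submanifold of codimension at least two is such a limit, with the mean curvature restricted to a union of intervals. They suggested that singular minimal sets should occur as well. Butscher and Mazzeo \cite{bm} and Butscher \cite{but2} obtained one-dimensional limits governed by the gradient of the ambient scalar curvature, under symmetry or non-degeneracy assumptions. In the round sphere this gradient vanishes, and the rotations make every such minimal submanifold degenerate.

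\paragraph{Statement of results.}
A \emph{$k$-varifold} is a finite measure $V$ on the bundle of tangent $k$-planes $S$ of $\Sph^{n+1}$. It is \emph{stationary} if $\int\mathrm{div}_SZ\,\dif V=0$ for every smooth vector field $Z$. Its support is understood as a subset of $\Sph^{n+1}$.

\begin{mainthm}\label{main1}
Let $K\subseteq\Sph^{n+1}$ be the support of a non-zero stationary $k$-varifold, where $1\le k\le n+1$, and suppose that $K$ is connected. Then for every sufficiently large $H$ there is a closed, connected, embedded hypersurface $\Sigma_H$ of constant mean curvature $H$, such that $\Sigma_H\to K$ in the Hausdorff distance as $H\to\infty$. No isometry of $\Sph^{n+1}$ other than the identity preserves $\Sigma_H$.
\end{mainthm}

Thus $K$ can be any connected balanced network, with no condition on its rank, angles or lengths. It can be any closed connected minimal submanifold. By summing countably many varifolds, it can also be any closed connected union of great circles.

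The hypersurfaces $\Sigma_H$ are glued along auxiliary networks close to $K$. The other two theorems concern gluing along a prescribed network, and need some terminology.

A \emph{net} $\Gamma$ is a finite connected graph with vertices at points $p_v\in\Sph^{n+1}$, whose edges $e$ are geodesic segments with lengths $\ell_e\in(0,\pi)$ and weights $w_e>0$. Longer edges are accommodated by subdividing them. The unit tangent vectors $T_{e,v}$ of the edges leaving a vertex $v$ are required to be distinct. The net is \emph{balanced} if
\[
\sum_{e\ni v}w_eT_{e,v}=0\qquad\text{for every }v.
\]
For $X\in\cX:=\bigoplus_vT_{p_v}\Sph^{n+1}$, let $\ell_e(X)$ be the length of $e$ after each $p_v$ has been moved to $\exp_{p_v}X_v$. A balanced net is a critical point of $\sum w_e\ell_e(X)$; let $Q$ be the Hessian at $X=0$. Let $\cF\subseteq\cX$ be the space of \emph{flexes}, on which all the differentials $\dif\ell_e$ vanish. Let $\cK\subseteq\cF\cap\ker Q$ consist of the restrictions of Killing fields.

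\begin{defn}
A balanced net is \emph{regular} if $\cF\cap\ker Q=\cK$. It is \emph{non-degenerate} if $Q$ is non-degenerate on $\cF/\cK$, and \emph{stable} if $Q$ is positive definite on $\cF/\cK$.
\end{defn}

Stable nets are non-degenerate, and non-degenerate nets are regular. The rank hypothesis of \cite{but}, for any choice of the numbers of spheres and windings, implies regularity. Indeed, an element of $\cF\cap\ker Q$ extends along the edges by Jacobi fields, and this extension displaces the spheres without changing the gaps or the balancing to first order. Symmetry groups, which are allowed in \cite{but}, are discussed at the end of Section \ref{sec:finite}.

\begin{defn}\label{def:glued}
A sequence of closed immersed hypersurfaces with constant mean curvatures $n\cot\alpha_k$, where $\sup\alpha_k<\pi/2$, is \emph{glued along $\Gamma$} if the following holds. Each is divided by disjoint $(n-1)$-spheres, its \emph{waists}, into pieces whose adjacency graph is a subdivision of $\Gamma$. Moreover, once distances are multiplied by $1/\alpha_k$:
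\begin{enumerate}
\item[(G1)] Each waist has a scale $\eps\to0$. After a further dilation by $1/\eps$, the hypersurface near it converges smoothly on compact sets to the unit catenoid, waist to waist.
\item[(G2)] Each piece has a centre. Outside the $\Lambda\eps$-neighbourhoods of its waists, it is a radial graph over the unit sphere about the centre, with one small disc removed for each waist. The $C^1$ norm of the graphing function tends to zero as $k\to\infty$ and then $\Lambda\to\infty$.
\item[(G3)] The centre of the piece belonging to a vertex $v$ tends to $p_v$. For its waist on the edge $e$, both the direction from the centre and the outward conormal tend to $T_{e,v}$, and $\eps^{n-1}/f_k\to w_e$. Here $f_k>0$ does not depend on $v$ or $e$.
\end{enumerate}
\end{defn}

\begin{mainthm}\label{main2}
Let $\Gamma$ be a balanced net.
\begin{enumerate}
\item[(a)] If $\Gamma$ is regular, then for every $H>0$ there is a sequence of hypersurfaces of constant mean curvature $H$ glued along $\Gamma$. The chains of spheres wind around the great circles containing the edges.
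\item[(b)] If $\Gamma$ is non-degenerate, then for every sufficiently large $H$ there is a hypersurface $\Sigma_H$ of constant mean curvature $H$ such that, as $H\to\infty$, the $\Sigma_H$ are glued along $\Gamma$ and converge to $\Gamma$. If $\Gamma$ is embedded and all angles between adjacent edges exceed $\pi/3$, then $\Sigma_H$ is embedded and is isotopic to the boundary of a regular neighbourhood of $\Gamma$.
\end{enumerate}
\end{mainthm}

\begin{mainthm}\label{main3}
Let $\Gamma$ be the balanced net formed by two great circles that meet at an angle $\theta\in(0,\pi/2)$, with arbitrary positive weights on the two circles. Then no sequence of CMC hypersurfaces is glued along $\Gamma$.
\end{mainthm}

So Butscher's theorem becomes false if its rank hypothesis is simply deleted, and the passage to auxiliary networks in Main Theorem \ref{main1} cannot be avoided within this method. Main Theorem \ref{main1} gives no bound on the topology of $\Sigma_H$ and no rate of convergence. No converse to it is proved here: it remains open whether every Hausdorff limit of connected embedded CMC hypersurfaces with $H\to\infty$ is a point or a limit of supports of stationary varifolds.

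\paragraph{The method.}
Sections \ref{sec:approx} and \ref{sec:exact} solve the CMC equation modulo a cokernel, with constants that do not depend on the number of spheres. The techniques there are those of Kapouleas \cite{kap} and Mazzeo and Pacard \cite{mp}. In Section \ref{sec:finite}, conservation of flux is used to prevent errors from accumulating along the chains.

Section \ref{sec:nets} approximates an arbitrary stationary varifold by stable nets with large angles. It uses the duality between motions and stresses of Roth and Whiteley \cite{rw}, and stability as defined above is a version of the prestress stability of \cite{cw}. Small networks are inserted at the vertices, an idea found in \cite{ampw} for a semilinear equation and in \cite{bmms} for cable webs. They are obtained from a variant of Chew's triangulations \cite{chew}. Section \ref{sec:appl} contains an example and the proof of Main Theorem \ref{main3}. The obstruction in that proof resembles the matching conditions of Kapouleas' doubling constructions \cite{kap2}.

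\section{Construction of the Approximate Solution}\label{sec:approx}

Fix $\alpha_*<\pi/2$ and let $0<\alpha\le\alpha_*$. In this section and the next, distances are multiplied by $1/\alpha$. The ambient curvature is then $\alpha^2$, and the spheres have radius one and mean curvature $h=n\alpha\cot\alpha$. Put $\sn r=\alpha^{-1}\sin\alpha r$ and $\cs r=\cos\alpha r$. All formul\ae\ extend smoothly to $\alpha=0$, and all estimates are uniform in $\alpha$.

\subsection{The Necks}

About a geodesic, the metric is $\cs^2r\,\dif z^2+\dif r^2+R^2g_{\Sph^{n-1}}$, where $R=\sn r$. Consider the Delaunay hypersurface of revolution with mean curvature $h$ and a waist of small radius $r=\eps$ at $z=0$. The angle $\varphi$ between its profile and $\partial_z$ satisfies
\begin{equation}\label{eq:first}
R^{n-1}\cs r\,\cos\varphi-\tfrac hnR^n=f_\eps,
\end{equation}
where the constant $f_\eps=\eps^{n-1}(1+O(\eps))$ increases with $\eps$.

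Fix a small $r_0>0$. The \emph{neck} is the part $r\le5r_0$ adjoining the waist. It consists of two graphs $z=\pm z_\eps(r)$ with $z_\eps'=\cot\varphi/\cs r$. The function $z_0$ describes the unit sphere centred on the axis at $z=1$. After dilation by $1/\eps$, the profile solves an ordinary differential equation depending smoothly on $\eps\ge0$. For $\eps=0$ the solution is the catenoid, with height $z_{\rm cat}(x)=\int_1^x(\sigma^{2n-2}-1)^{-1/2}\dif\sigma$. From \eqref{eq:first},
\begin{equation}\label{eq:profile}
|\partial_r^k(z_\eps-z_0)|\le C_k\,\eps^{n-1}r^{2-n-k}\qquad(2\eps\le r\le5r_0,\ k\ge1).
\end{equation}
Define the \emph{gap} of the neck to be $\tau(\eps)=2(z_\eps-z_0)(r_0)$.

\begin{lemma}\label{lem:gap}
For small $\eps$ the gap increases with $\eps$. The resulting increasing function $\ff(\tau)=f_\eps$ satisfies $\ff(\tau)=o(\tau)$ and $\ff(\lambda\tau)/\ff(\tau)\to\lambda^{n-1}$ as $\tau\to0$, locally uniformly in $\lambda>0$.
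\end{lemma}

\begin{proof}
Write $z_\eps(r_0)=z_\eps(\Lambda\eps)+\int_{\Lambda\eps}^{r_0}z_\eps'$. The integrand increases with $\eps$, so $\frac12\tau'(\eps)\ge z_{\rm cat}(\Lambda)-\Lambda z_{\rm cat}'(\Lambda)+o(1)$. This is positive for a large fixed $\Lambda$.

If $n\ge3$, the same splitting and \eqref{eq:profile} give $\tau\sim2z_{\rm cat}(\infty)\,\eps$. If $n=2$, then $z_\eps'-z_0'=(f_\eps/r)(1+O(\eps/r+r))$ for $r\ge2\eps$, so $\tau\sim2\eps\log(1/\eps)$. The assertions about $\ff$ follow.
\end{proof}

Two points $c,c'$ at distance $2+\tau$ therefore determine a neck with gap $\tau$, whose axis passes through them and whose waist lies halfway between them. By \eqref{eq:profile}, in the region $r\ge r_0$ its two halves are within $O(\ff(\tau))$, in every $C^k$ norm, of the unit spheres about $c$ and $c'$.

\subsection{Assembling the Spheres and Necks}

A \emph{configuration at scale $\tau$} is a finite graph with vertices at points $x_i$, subject to two conditions. Adjacent points are at distance $2+\tau_{ij}$ with $\tau/C\le\tau_{ij}\le C\tau$. The directions $T_{ij}$ from $x_i$ to its neighbours make angles at least $\theta_0>0$ with each other. Put $f=\ff(\tau)$. The constants below depend on $n,\alpha_*,C,\theta_0$, but not on the number of points.

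Let $S_i$ be the unit sphere about $x_i$, and let $L_S$ be its Jacobi operator. The kernel of $L_S$ consists of the functions $\lambda_\xi(\exp_{x_i}\vartheta)=\langle\xi,\vartheta\rangle$ with $\xi\in T_{x_i}$. Let $d$ denote the distance in $S_i$ from the point $q_{ij}$ facing $x_j$. Take $r_0$ so small that the caps $d\le4r_0$ are disjoint. Let $\chi_{ij}$ be a fixed cut-off function of $d$, equal to $1$ for $d\le2r_0$ and to $0$ for $d\ge3r_0$.

For each ordered pair of neighbours choose a \emph{dislocation} $\xi_{ij}\in T_{x_i}$ with $|\xi_{ij}|\le C_0f$. The constant $C_0$ is fixed in Proposition \ref{prop:nonlin}. Until then $\tau$ is taken small in terms of $C_0$, and no other constant depends on $C_0$.

Insert the neck determined by $\exp_{x_i}\xi_{ij}$ and $\exp_{x_j}\xi_{ji}$. Over $\sqrt\tau\le d\le4r_0$, one half of this neck is the radial graph over $S_i$ of a function $\phi_{ij}$. The unit sphere about $\exp_{x_i}\xi$ is the graph of $\lambda_\xi+O(|\xi|^2)$, and $C_0f=o(\tau)$. Hence \eqref{eq:profile} gives
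\begin{equation}\label{eq:phi}
d^k|\nabla^k\phi_{ij}|\le C_k\tau,\qquad\text{and}\qquad
\phi_{ij}=\lambda_{\xi_{ij}}+O(f)\ \text{ in }C^k(\{2r_0\le d\le3r_0\}).
\end{equation}

\begin{defn}
The \emph{approximate solution} $M$ is the closed immersed hypersurface formed by the graphs of $\sum_j\chi_{ij}\phi_{ij}$ over the spheres $S_i$ with the caps $d<\sqrt\tau$ removed, together with the central parts of the necks.
\end{defn}

Outside the central parts, functions on $M$ are identified with functions on the $S_i$ by radial projection. Put $\zeta_i=1-\sum_j\chi_{ij}$. For families $\xi=(\xi_{ij})$ and $a=(a_i)$ with $a_i\in T_{x_i}$, define
\[
D\xi=\sum_{i,j}L_S(\chi_{ij}\lambda_{\xi_{ij}}),\qquad Za=\sum_i\zeta_i\lambda_{a_i}.
\]
Such families are always measured in the maximum norm. Both $H_M-h$ and $D\xi$ are supported in the annuli $2r_0\le d\le3r_0$. By \eqref{eq:phi},
\begin{equation}\label{eq:error}
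E:=H_M-h+D\xi=O(f)\quad\text{in }C^1.
\end{equation}

\section{The Exact Solution up to Finite-Dimensional Error}\label{sec:exact}

\subsection{Weighted Norms}

Let $\rho=\min(r,r_0)$ on the necks and $\rho=r_0$ elsewhere. Fix $\beta\in(0,1)$. Let $\|u\|_{k,\delta}$ be the supremum over $x\in M$ of $\rho(x)^{-\delta}$ times the $C^{k,\beta}$ norm of $u$ on the unit ball about $x$, both the ball and the norm being taken in the metric $\rho(x)^{-2}100\,g_M$. The mean curvature of the outward normal graph $M_u$ is
\[
H_{M_u}=H_M-L_Mu+\mathcal N(u),\qquad L_M=\Delta+|A|^2+n\alpha^2 .
\]
Since $|\nabla^kA|\le C_k\rho^{-1-k}$, scaling gives, for small $u$ and $u'$,
\begin{equation}\label{eq:quad}
\|\mathcal N(u)-\mathcal N(u')\|_{0,-1/2}\le C\big(\|u\|_{2,3/2}+\|u'\|_{2,3/2}\big)\|u-u'\|_{2,3/2}.
\end{equation}

\subsection{The Linear Analysis}

\begin{lemma}\label{lem:neck}
On the part $r\le r_0$ of a neck, the equation $L_Mv=g$ has a solution depending linearly on $g$ and satisfying $\|v\|_{2,3/2}\le C\|g\|_{0,-1/2}$ on $r\le\frac34r_0$.
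\end{lemma}

\begin{proof}
Let $s$ be arc length along the profile, and define $t$ by $\dif t=\dif s/R$ with $t=0$ at the waist. Put $b=(f_\eps R^{1-n})^2\le1$. By \eqref{eq:first} the principal curvatures are $h/n+f_\eps R^{-n}$, with multiplicity $n-1$, and $h/n-(n-1)f_\eps R^{-n}$. Therefore
\begin{gather*}
R^2L_M=\partial_t^2+(n-2)R_s\partial_t+\Delta_{\Sph^{n-1}}+q,\qquad q=n(n-1)b+O(R^2),\\
\partial_t\log R=R_s,\qquad R_s^2=1-b+O(R),\qquad RR_{ss}=(n-1)b+O(R).
\end{gather*}
Normalize $\|g\|_{0,-1/2}=1$, so that $|R^2g|\le CR^{3/2}$, and expand in spherical harmonics.

For the harmonics of degree $0$ and $1$, solve the ordinary differential equations with zero Cauchy data at $t=0$. Their coefficients are uniformly bounded. If $T$ is large and $r_0$ is small, then for $t\ge T$ the coefficients are as close as desired to those of constant coefficient equations with characteristic roots $\{0,2-n\}$ and $\{1,1-n\}$. Solutions of the homogeneous equations then grow by at most $Ce^{5(t-t')/4}$ from $t'$ to $t$, while $R$ grows by at least $e^{9(t-t')/10}$. Since $\frac32\cdot\frac9{10}>\frac54$, variation of constants gives $|v|\le CR^{3/2}$. The same holds for $t\le0$.

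For the remaining harmonics, impose zero Dirichlet data at $r=r_0$. Let $P=\partial_t^2+(n-2)R_s\partial_t+q-2n$. Since $-\Delta_{\Sph^{n-1}}\ge2n$ on these harmonics, the function $y(t)=\|v(t,\cdot)\|_{L^2(\Sph^{n-1})}$ satisfies $Py\ge-CR^{3/2}$ wherever it is positive. One computes
\[
PR^\gamma=R^\gamma\big[\gamma(\gamma+n-2)(1-b)+(n-1)(\gamma+n)b-2n+O(r_0)\big].
\]
Apart from the error term, the bracket equals $-(n+1)$ for $\gamma=1-n$, and equals $-\frac n2-\frac34+(n^2-n-\frac34)b$ for $\gamma=\frac32$.

If $n=2$, put $B=R^{3/2}$. If $n\ge3$, put $B=R^{3/2}+n^2R_0^{n+1/2}R^{1-n}$ with $R_0=\sn\eps$, and note that $bR^{3/2}\le R_0^{n+1/2}R^{1-n}$. In both cases $PB\le-\frac14R^{3/2}$ and $0<B\le CR^{3/2}$. The maximum principle applied to $y/B$ gives $y\le CR^{3/2}$. The same argument gives uniqueness, hence existence, for the Dirichlet problem. Interior estimates on intervals of fixed length in $t$ complete the proof.
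\end{proof}

\begin{prop}\label{prop:lin}
For small $\tau$ there is a linear operator $\mathcal R:g\mapsto(u,\xi',a)$ such that
\[
L_Mu+D\xi'+Za=g,\qquad\|u\|_{2,3/2}+|\xi'|+|a|\le C\|g\|_{0,-1/2}.
\]
\end{prop}

\begin{proof}
Let $\|g\|_{0,-1/2}=1$. On each neck take $v$ from Lemma \ref{lem:neck} and multiply it by a cut-off function that equals $1$ for $r\le\frac12r_0$ and $0$ for $r\ge\frac34r_0$. Let $u_0$ be the sum of these functions. Then $\hat g=g-L_Mu_0$ vanishes for $r\le\frac12r_0$, and it is bounded in $C^{0,\beta}(S_i)$.

The form $\int\zeta_i\lambda_a\lambda_{a'}$ is uniformly positive definite. So there are unique $a_i$ and $W_i\perp\ker L_S$ with $L_SW_i=\hat g-\zeta_i\lambda_{a_i}$, and these are bounded. Choose $\xi_{ij}'$ so that $W_i-\lambda_{\xi_{ij}'}$ and its gradient vanish at $q_{ij}$. Put $\tilde W_i=W_i-\sum_j\chi_{ij}\lambda_{\xi_{ij}'}$. Then $L_S\tilde W_i=\hat g-Za-D\xi'$ on $S_i$. Near $q_{ij}$ the right side vanishes, and $d^k|\nabla^k\tilde W_i|\le C_kd^2$.

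Let $\eta$ vanish for $d\le\sqrt\tau$ and equal $1$ for $d\ge2\sqrt\tau$, and put $u=u_0+\sum\eta\tilde W_i$. Then
\[
L_Mu+D\xi'+Za-g=\sum_i\Big((L_M-L_S)(\eta\tilde W_i)+[L_S,\eta]\tilde W_i\Big).
\]
By \eqref{eq:phi}, the operator $d^2(L_M-L_S)$ has coefficients $O(\tau)$ when written in terms of $d\nabla$. So the first term has norm $O(\tau)$. The second term is $O(1)$ and is supported where $\rho$ is comparable to $\sqrt\tau$, so it has norm $O(\tau^{1/4})$. A Neumann series now gives $\mathcal R$.
\end{proof}

\subsection{The Non-Linear Problem}

\begin{prop}\label{prop:nonlin}
There is $C_0$ such that the following holds for small $\tau$. For every configuration and all dislocations with $|\xi|\le C_0f$ there is a triple $(u,\xi',a)$, depending continuously on the configuration and on $\xi$, with
\[
H_{M_u}-h=D(\xi'-\xi)+Za,\qquad\|u\|_{2,3/2}+|\xi'|+|a|\le C_0f.
\]
\end{prop}

\begin{proof}
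It suffices to solve $(u,\xi',a)=\mathcal R(E+\mathcal N(u))$. By \eqref{eq:error} and Proposition \ref{prop:lin}, $\mathcal RE$ has norm at most $Cf$, with $C$ independent of $C_0$. Take $C_0=2C$. By \eqref{eq:quad}, the right side is a contraction of the ball of radius $C_0f$. After nearby hypersurfaces $M$ are identified by a smooth family of diffeomorphisms, every operator used above depends continuously on the parameters. Hence so does the fixed point.
\end{proof}

\section{Solution of the Finite-Dimensional Problem}\label{sec:finite}

\subsection{The Fluxes of the Necks}

Let $c$ be the image in $M_u$ of the waist between $S_i$ and $S_j$, and let $c^*$ be a small disc spanning it. Let $\nu_c$ be the conormal of $c$ and $\nu_*$ the normal of $c^*$, both pointing towards $x_j$. For a Killing field $Y$ define
\[
F_{ij}(Y)=\frac{\alpha}{|\Sph^{n-1}|}\Big(\int_c\langle\nu_c,Y\rangle-h\int_{c^*}\langle\nu_*,Y\rangle\Big)=-F_{ji}(Y),
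\]
where the integrals are computed in the dilated metric. If $\Sigma_i$ is the piece of $M_u$ cut out by the waists around $S_i$, the divergence theorem gives the balancing formula of \cite{kks}:
\begin{equation}\label{eq:kks}
\sum_jF_{ij}(Y)=-\frac{\alpha}{|\Sph^{n-1}|}\int_{\Sigma_i}(H_{M_u}-h)\langle\nu,Y\rangle.
\end{equation}
In the rest of this section, vectors and distances are measured in the unit sphere. Put $\|Y\|_i=|Y(x_i)|+\alpha|\nabla Y(x_i)|$. These norms are uniformly equivalent at adjacent centres.

\begin{lemma}\label{lem:flux}
There are numbers $f_{ij}=\ff(\tau_{ij}+O(f))$ such that
\begin{equation}\label{eq:flux}
F_{ij}(Y)=f_{ij}\langle Y(x_i),T_{ij}\rangle+O(f^2)\|Y\|_i.
\end{equation}
If $\xi'=\xi$, then there are vectors $A_i$, with $A_i=0$ only if $a_i=0$, such that
\begin{equation}\label{eq:defect}
\sum_jF_{ij}(Y)=\langle A_i,Y(x_i)\rangle+O(f|A_i|)\|Y\|_i.
\end{equation}
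\end{lemma}

\begin{proof}
The flux of an unperturbed neck is invariant under the group $O(n)$ fixing its axis. By \eqref{eq:first}, it is therefore $f_\eps$ times the component of $Y$ along the axis. Take $f_{ij}=f_\eps$. In the dilated metric, the axis is $O(f)$-close in $C^1$ to the segment $x_ix_j$. On the waist, whose area is $O(f)$, one has $|u|/\rho+|\nabla u|=O(f)$. This proves \eqref{eq:flux}.

If $\xi'=\xi$, then $H_{M_u}-h=\zeta_i\lambda_{a_i}$ on $\Sigma_i$. On the support of $\zeta_i$, the piece $\Sigma_i$ is $O(f)$-close in $C^1$ to $S_i$, and on $S_i$ one has $\langle\nu,Y\rangle=\lambda_{Y(x_i)}$. So \eqref{eq:defect} follows from \eqref{eq:kks} and the uniform positivity of $\int\zeta_i\lambda_a\lambda_{a'}$.
\end{proof}

\subsection{Closing the Chains}

Let $\Gamma$ be a balanced net. On the edge $e$ place a chain with $N_e$ necks that makes $m_e$ additional turns around the great circle of $e$. Its \emph{slack} and its mean gap are
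\[
g_e=\ell_e+2\pi m_e-2\alpha N_e,\qquad\tau_e=g_e/(\alpha N_e).
\]

\begin{prop}\label{prop:close}
Consider a sequence of data $(\alpha,N_e,m_e)$ with $\alpha\le\alpha_*$ and $\tau_e/\tau\to w_e^{1/(n-1)}$ for some $\tau\to0^+$. Suppose that one of the following holds.
\begin{enumerate}
\item[(I)] $g_e\to g_e^*\in(0,\infty)$, and $Q+(n-1)\sum_e(w_e/g_e^*)\,\dif\ell_e^2$ is non-degenerate on $\cX/\cK$.
\item[(II)] $g_e/g\to\hat g_e\in(0,\infty)$ for some $g\to0^+$, and $\Gamma$ is non-degenerate.
\end{enumerate}
Then, for all but finitely many terms, the centres and dislocations can be chosen so that $M_u$ has constant mean curvature. The resulting sequence is glued along $\Gamma$.
\end{prop}

\begin{proof}
\emph{Step 1. The parameters.} Let $X\in\cK^\perp$ range over the closed ball of radius $\varrho$ in case (I), or $\varrho g$ in case (II). Here $\varrho$ is small enough that $|\ell_e(X)-\ell_e|\le g_e/2$. Move the vertices to $\exp_{p_v}X_v$, and put
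\[
\tau_e(X)=\tau_e\Big(1+\frac{\ell_e(X)-\ell_e}{g_e}\Big).
\]
Fix an edge $e$ and write $N=N_e$. Let $\gamma$ be the unit speed great circle that extends the displaced edge and starts at one of its ends, and let $\Pi\subseteq\R^{n+2}$ be its plane. Choose numbers $\sigma_1,\dots,\sigma_N$ with sum zero and $|\sigma_j|\le\tau_e/4$. Choose $y_1,\dots,y_{N-1}\in\Pi^\perp$ with $|y_j|\le C_1\alpha f$. Put $y_0=y_N=0$, $s_0=0$ and
\[
t_j=\tau_e(X)+\sigma_j,\qquad s_j=s_{j-1}+\alpha(2+t_j),\qquad x_j=\sqrt{1-|y_j|^2}\,\gamma(s_j)+y_j.
\]
Then $s_N=\ell_e(X)+2\pi m_e$, so $x_0$ and $x_N$ are the displaced vertices. The link from $x_{j-1}$ to $x_j$ has gap $t_j+O(C_1^2f^2)$, and its direction differs from $\gamma'$ by $O(C_1f)$.

Doing this on every edge gives a configuration at scale $\tau$. Together with the dislocations, the parameters range over a compact convex set, once the spaces $\Pi^\perp$ and $T_{x_j}$ are trivialized by parallel transport along rays in the parameter space. A continuous map of this set into itself will now be defined. The constants implied in Step 2 do not depend on $C_1$ when $\tau$ is small.

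\emph{Step 2. The map.} The dislocations are mapped by $\xi\mapsto\xi'$.

Let $F_j$ be the flux from $x_{j-1}$ to $x_j$. Let $Y_0$ be the rotation of $\Pi$ with $Y_0\gamma=\gamma'$. For $\mathbf e\in\Pi^\perp$ put $Y_{s,\mathbf e}(x)=\langle x,\mathbf e\rangle\gamma'(s)-\langle x,\gamma'(s)\rangle\mathbf e$. Define $\phi_j\in\R$ and $J_j:\R\to\Pi^\perp$ by
\[
\phi_j=F_j(Y_0),\qquad\langle J_j(s),\mathbf e\rangle=F_j(Y_{s,\mathbf e}).
\]
Then $J_j''+J_j=0$. The field $Y_{s_j,\mathbf e}$ equals $\langle y_j,\mathbf e\rangle\gamma'(s_j)$ at $x_j$, so $\|Y_{s_j,\mathbf e}\|_j\le C\alpha|\mathbf e|$. Write $f_j$ for the constant $f_{ij}$ of the $j$th link. By \eqref{eq:flux} and Lemma \ref{lem:gap},
\begin{gather*}
\hat t_j:=\ff^{-1}(\phi_j)=t_j+o(\tau),\\
J_j(s_j)=f_jy_j+O(\alpha f^2),\qquad J_{j+1}(s_j)=f_{j+1}y_j+O(\alpha f^2).
\end{gather*}
Let $\bar t$ be the mean of the $\hat t_j$. Let $J_e$ be the solution of $J''+J=0$ that agrees with $J_1$ at $s_0$ and with $J_N$ at $s_N$. Since $y_0=y_N=0$ and $\sin s_N=\sin\ell_e(X)$ is bounded away from zero, $J_e=O(\alpha f^2)$ in $C^1$. Map
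\[
\sigma_j\mapsto\sigma_j-\hat t_j+\bar t,\qquad
y_j\mapsto y_j+\frac{2J_e(s_j)-J_j(s_j)-J_{j+1}(s_j)}{f_j+f_{j+1}}.
\]
The new $\sigma_j$ have sum zero and are $o(\tau)$. The new $y_j$ are $O(\alpha f)$, so they lie in the allowed range if $C_1$ is chosen large.

It remains to map $X$. Put $\phi_e=\ff(\bar t)$. At each vertex put $B_v=\sum_{e\ni v}(\phi_e\gamma_e'(0)+J_e'(0))$, where each edge is parametrized starting from $v$. Reversing an edge does not change $\phi_e$ and merely reparametrizes $J_e$. Pulling back $-(B_v)$ by the exponential maps gives a covector $\mathcal B$ on $\cX$ with
\[
\frac{\mathcal B}{f}=\sum_e\Big[w_e\Big(1+\frac{\ell_e(X)-\ell_e}{g_e}\Big)^{n-1}+o(1)\Big]\dif\ell_e\big|_X+O(\alpha f).
\]
In case (I), the restriction of $\mathcal B/f$ to $\cK^\perp$ converges uniformly to a smooth function $\Psi(X)$. It vanishes at $0$ because $\Gamma$ is balanced, and its derivative there is the form in (I).

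In case (II), write $X=g\hat X$. Divide the restriction of $\mathcal B$ to $\cF^\perp$ by $f$, and its restriction to $\cF\cap\cK^\perp$ by $fg$. Note that $\alpha f/g\le Cf/\tau\to0$. With $W_e=w_e(1+\dif\ell_e(\hat X)/\hat g_e)^{n-1}$, the result converges uniformly to
\[
\Psi(\hat X)=\Big(\sum_eW_e\,\dif\ell_e\big|_{\cF^\perp},\ \sum_eW_e\,\nabla^2\ell_e(\hat X,\cdot)\big|_{\cF\cap\cK^\perp}\Big).
\]
Again $\Psi(0)=0$. Its derivative at $0$ is block triangular. The diagonal blocks are the positive definite form $(n-1)\sum(w_e/\hat g_e)\dif\ell_e^2$ on $\cF^\perp$ and the non-degenerate form $Q$ on $\cF\cap\cK^\perp$.

In either case, subtract from $X$ (or $\hat X$) the image of the rescaled covector under $\mathrm D\Psi(0)^{-1}$. For small fixed $\varrho$ this eventually maps the ball into itself. Brouwer's theorem gives a fixed point of the whole map. As $0$ is the only zero of $\Psi$ in the ball, $X$ (or $\hat X$) tends to zero along the sequence.

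\emph{Step 3. The interior spheres.} At the fixed point $\xi'=\xi$, so \eqref{eq:defect} holds. Along each chain all the $\phi_j$ equal $\phi_e$, and the functions $I_j=J_j-J_e$ satisfy
\[
I_1(s_0)=0,\qquad I_j(s_j)+I_{j+1}(s_j)=0\quad(0<j<N),\qquad I_N(s_N)=0.
\]
Let $A=\max_{0<j<N}|A_j|$. The left side of \eqref{eq:defect} at $x_j$ is $F_{j+1}-F_j$. Taking $Y=Y_0$ gives $\langle A_j,\gamma'(s_j)\rangle=O(fA)$. Taking $Y=Y_{s_j,\mathbf e}$ gives $I_{j+1}(s_j)-I_j(s_j)=O(\alpha fA)$.

Hence each $I_j$ is $O(\alpha fA)$ at both $s_{j-1}$ and $s_j$. Since $s_j-s_{j-1}$ is close to $2\alpha\le2\alpha_*<\pi$, it follows that $I_j'=O(fA)$. Finally take $Y=\partial_sY_{s,\mathbf e}|_{s=s_j}$, which equals $\mathbf e+O(\alpha f)$ at $x_j$. This gives
\[
\langle A_j,\mathbf e\rangle=\langle I_{j+1}'(s_j)-I_j'(s_j),\mathbf e\rangle+O(fA)=O(fA).
\]
Thus $A\le CfA$, and so $A=0$. Consequently all the $F_j$ along the chain coincide, and $J_j=J_e$.

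\emph{Step 4. The vertices.} Apply \eqref{eq:defect} at a displaced vertex to the Killing fields whose covariant derivative vanishes there. By Step 3 the left side is the inner product of $Y$ with $B_v$, so $B_v=A_v+O(f|A_v|)$.

Now sum \eqref{eq:defect} over all spheres. The fluxes cancel in pairs, so
\[
\sum_v\langle B_v,Y(\exp_{p_v}X_v)\rangle=O(f|B||Y|)\qquad\text{for every Killing field }Y.
\]
Since $\mathcal B$ vanishes on $\cK^\perp$, it is dual to the restriction of a Killing field $Y$ with $|Y|\le C|B|$. This choice of $Y$ gives $|B|^2\le C(f+|X|)|B|^2$, whence $B=0$.

Therefore $a=0$, and $M_u$ has constant mean curvature. It is smooth by elliptic regularity. Properties (G1)--(G3), with $f_k=f$, follow from the construction and the bound on $u$.
\end{proof}

\subsection{Conclusion of the Proof of Main Theorem 2}

(a) Fix $\alpha$ with $n\cot\alpha=H$. The determinant of $Q+\sum\kappa_ew_e\,\dif\ell_e^2$ on $\cX/\cK$ is a polynomial in the $\kappa_e$. It does not vanish when every $\kappa_e=\sqrt{-1}$. Indeed, pairing a complex null vector with its conjugate shows that its real and imaginary parts are flexes. They then lie in $\ker Q$, and so in $\cK$ by regularity.

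The closure of $\ell_e+2\pi\Z+2\alpha\Z$ contains infinitely many positive numbers. One can therefore choose positive $g_e^*$ in these closures so that the form in (I) is non-degenerate. For each $\eta>0$, the integers $N$ for which $\ell_e-2\alpha N$ is within $\eta$ of $g_e^*$ modulo $2\pi$ have bounded gaps. Hence, as $\tau\to0$, one can choose $N_e\sim g_e^*/(\alpha\tau w_e^{1/(n-1)})$ and $m_e$ so that $g_e\to g_e^*$. Case (I) of Proposition \ref{prop:close} applies.

(b) For every small $\alpha$ put
\[
\tau=g=\sqrt\alpha,\qquad m_e=0,\qquad N_e=\big\lfloor\ell_e/\big(\alpha(2+\tau w_e^{1/(n-1)})\big)\big\rfloor .
\]
Then $\tau_e=\tau w_e^{1/(n-1)}+O(\alpha)$ and $g_e/g\to\frac12\ell_ew_e^{1/(n-1)}$. So case (II) applies along every sequence $\alpha\to0$, and the hypersurfaces converge to $\Gamma$.

Suppose that $\Gamma$ is embedded with all angles greater than $\pi/3$. Then non-adjacent centres are at distance at least $(2+c)\alpha$ for a fixed $c>0$, so $M$ is embedded and bounds a regular neighbourhood of a net isotopic to $\Gamma$. In the dilated metric, the two sheets of a neck are at distance at least $c(\eps+r^2)$ for $r\ge2\eps$. On the other hand $|u|\le Cf\rho^{3/2}=o(\eps+\rho^2)$ and $|u|/\rho+|\nabla u|=o(1)$. Hence the graphs $M_{tu}$ with $0\le t\le1$ are all embedded. \hfill\qedsymbol

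\begin{rmk}
Suppose that a closed subgroup $G\subseteq O(n+2)$ preserves the weighted net and the data. Every step above commutes with $G$, including the reversal of edges, so Brouwer's theorem can be applied to the $G$-invariant parameters. Proposition \ref{prop:close} and Main Theorem \ref{main2} then produce $G$-invariant hypersurfaces, and their hypotheses need only be checked on the $G$-invariant part of $\cX$.
\end{rmk}

\section{Construction of Stable Nets}\label{sec:nets}

Main Theorem \ref{main1} will follow from Main Theorem \ref{main2}(b) once $K$ has been approximated by embedded stable nets whose angles exceed $\pi/3$. Stability is arranged first, and the angles afterwards.

\subsection{From a Varifold to a Net}

\begin{prop}\label{prop:thick}
Let $K$ be as in Main Theorem \ref{main1}. Arbitrarily close to $K$ there is an embedded balanced net with $\cF=\cK$, whose vertices all have valence at least three, and which is preserved by no non-trivial isometry.
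\end{prop}

\begin{proof}
Fix a small $\delta>0$. Constants in this proof may depend on $\delta$ and on the varifold $V$.

\emph{Step 1. Approximate balancing.} Let $\mu$ be the projection of $V$ to $\Sph^{n+1}$, normalized to have mass one, and let $V_x$ be the conditional probability measures on planes. For smooth $\psi$ put
\[
\mathcal L\psi(x)=\frac1k\int\mathrm{tr}_S\nabla^2\psi(x)\,\dif V_x(S).
\]
Stationarity, applied to $\psi'\nabla\psi$, gives
\[
-\int\psi'\mathcal L\psi\,\dif\mu=\frac1k\int\langle\nabla_S\psi,\nabla_S\psi'\rangle\,\dif V .
\]
Thus $-\mathcal L$ is a well defined, non-negative, symmetric operator with dense domain in $L^2(\mu)$. Its quadratic form does not increase when $\psi$ is composed with a smooth $1$-Lipschitz function. The closure of such a form is a Dirichlet form, and the associated self-adjoint semigroup $P_t$ preserves positivity \cite[Theorems 3.1.1 and 1.4.1]{fot}.

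Since $\mathcal L1=0$ and $\mathcal Lx=-x$ for the coordinate functions, one has $P_t1=1$ and $P_tx=e^{-t}x$. For $p\in\Sph^{n+1}$ it follows that $P_s|x-p|^2\le|x-p|^2+2s$. Also $|\mathcal L|x-p|^4|\le C|x-p|^2$. Integrating in $s$ gives
\begin{equation}\label{eq:fourth}
P_t|x-p|^4\le|x-p|^4+Ct|x-p|^2+Ct^2.
\end{equation}

For small $t$, partition $K$, up to a null set, into finitely many Borel sets $K_i$ with diameter at most $t^2$ and measure $\mu_i>0$. Pick $p_i\in K_i$, and put $\omega_{ij}=t^{-1}\langle1_{K_i},P_t1_{K_j}\rangle=\omega_{ji}\ge0$. Since $P_t$ is a contraction of $L^\infty$,
\[
\sum_j\omega_{ij}(p_j-p_i)=\mu_i(-p_i+O(t)),\qquad\sum_j\omega_{ij}|p_j-p_i|^4\le Ct\mu_i,
\]
where the second estimate uses \eqref{eq:fourth}. Reset $\omega_{ij}=0$ whenever $|p_i-p_j|>\delta$. By the second estimate, the first remains true.

\emph{Step 2. Thickening.} Let $\mathbf e_a$ run over the standard basis vectors of $\R^{n+2}$ and their negatives. Replace $p_i$ by the cluster of vectors $x_{ia}=p_i+\delta\mathbf e_a$. Join two distinct labels $ia$ and $jb$ by an edge whenever $|p_i-p_j|\le\delta$. A \emph{motion} is a family of vectors $X_{ia}\perp x_{ia}$. It is \emph{expansive} if on every edge
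\[
\ee(ia,jb):=-\langle X_{ia},x_{jb}\rangle-\langle X_{jb},x_{ia}\rangle\ge0.
\]
The claim is that, for small $t$, every expansive motion has the form $X_{ia}=Yx_{ia}$ with $Y$ skew.

Give the edge $(ia,ja)$ the coefficient $\omega_{ij}$, the edge $(ia,ib)$ the coefficient $\mu_i/(2n+4)$, and all other edges the coefficient zero. The weighted sum of the edge vectors leaving $x_{ia}$ is
\[
\mu_i(-p_i+O(t))-\mu_i\delta\mathbf e_a=-\mu_ix_{ia}+O(t\mu_i).
\]
Let $X$ be expansive. Put $\ee_i=\max_{a\ne b}\ee(ia,ib)$ and $\|X\|=\sum_i\mu_i\max_a|X_{ia}|$. Take the inner product of the last display with $X_{ia}$ and sum over all labels. The result is minus the weighted sum of the non-negative numbers $\ee$, so
\begin{equation}\label{eq:virial}
\sum_i\mu_i\ee_i\le Ct\|X\|.
\end{equation}

Fix $i$, and let $\mathbf x$ and $\mathbf X$ be the matrices with columns $x_{ia}$ and $X_{ia}$. Since $\mathbf x\mathbf x^{T}\ge2\delta^2I$, the matrix $\mathbf x$ has a bounded right inverse $\mathbf x^+$. Multiply the relation $\mathbf X^T\mathbf x+\mathbf x^T\mathbf X=O(\ee_i)$ on the right by $I-\mathbf x^+\mathbf x$. This gives $\mathbf X=\mathbf X\mathbf x^+\mathbf x+O(\ee_i)$. Multiplying the relation instead by $(\mathbf x^+)^T$ and $\mathbf x^+$ shows that $\mathbf X\mathbf x^+$ is skew up to $O(\ee_i)$. So there is a skew $Y_i$ with
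\begin{equation}\label{eq:cluster}
|X_{ia}-Y_ix_{ia}|\le C\ee_i\qquad\text{for all }a.
\end{equation}

Now let $|p_i-p_j|\le\delta'\le\delta$. The inequality $\ee(ia,jb)\ge0$ and \eqref{eq:cluster} give
\[
\langle(Y_i-Y_j)x_{ia},x_{ib}\rangle\le C(\ee_i+\ee_j)+C\delta'|Y_i-Y_j|.
\]
The left side changes sign when $a$ and $b$ are exchanged, so its absolute value obeys the same bound. If $\delta'$ is fixed small in terms of $\delta$, it follows that
\begin{equation}\label{eq:lock}
|Y_i-Y_j|\le C(\ee_i+\ee_j)\qquad\text{whenever }|p_i-p_j|\le\delta'.
\end{equation}

Cover $K$ by finitely many balls of radius $\delta'/10$ centred in $K$, independently of $t$. Each has positive measure. So for small $t$ each concentric ball of twice the radius contains some $p_i$ with $\ee_i\le C\sum_j\mu_j\ee_j$. Since $K$ is connected, \eqref{eq:lock} along chains of these balls gives one skew $Y$ with $|Y_i-Y|\le C(\ee_i+\sum_j\mu_j\ee_j)$ for all $i$. Hence $\|X-Yx\|\le C\sum\mu_i\ee_i$. The motion $X-Yx$ has the same numbers $\ee$ as $X$, so \eqref{eq:virial} gives $\|X-Yx\|\le Ct\|X-Yx\|$. This proves the claim.

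\emph{Step 3. Exact balancing.} The property just proved persists under small perturbations of the $x_{ia}$. Otherwise a limit of unit expansive motions orthogonal to the rotations would contradict it. It is also unaffected by rescaling each $x_{ia}$ by a positive number.

Perturb the vectors so that any four are linearly independent and all the angles between pairs of them are distinct, and normalize them. The edges now form a connected embedded net within $C(n)\delta$ of $K$ in the Hausdorff distance, and each vertex has valence at least $2n+3$. An isometry preserving the net permutes the vertices, hence fixes each of them, hence is the identity.

For unit vectors one has $\ee=\sin\ell_e\,\dif\ell_e(X)$. The claim therefore shows that $\cF=\cK$, and that the image of $X\mapsto(\dif\ell_e(X))_e$ meets the closed positive orthant only at $0$. By Stiemke's theorem of the alternative, this image is orthogonal to a vector $(w_e)$ with all entries positive. These weights balance the net.
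\end{proof}

\subsection{Inserting Small Networks at the Vertices}

Let $\Gamma$ be a balanced net, and choose an integer $k_e\ge1$ for each edge. A \emph{hub} at $v$ is a finite connected graph in $T_{p_v}\Sph^{n+1}$, with straight edges of positive weight, together with rays issuing from its nodes. For each $e\ni v$ there must be exactly $k_e$ rays with direction $T_{e,v}$, each of weight $w_e/k_e$, and there are no other rays. The edges and rays must be balanced at each node and may meet only at common nodes. If $k_e>1$ for some $e\ni v$, the hub is required to lie in a two-dimensional plane.

\begin{lemma}\label{lem:hub}
Let $\Gamma$ be embedded and stable, and let a hub be given at each vertex. Then there are embedded, stable, balanced nets $\Gamma_\sigma$, converging to $\Gamma$ as $\sigma\to0$, in which each vertex is replaced by its hub and each edge $e$ by $k_e$ edges. The angles of $\Gamma_\sigma$ converge to those of the hubs.
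\end{lemma}

\begin{proof}
First match the rays at the two ends of an edge $e$ with $k_e>1$. At each end their transverse offsets are distinct multiples of one unit vector normal to $e$. Choose the signs of these two vectors so that, after parallel transport along $e$, their inner product is non-negative. Match the rays in increasing order of offset. Call the resulting edges, and the edges with $k_e=1$, \emph{cables}.

Let $y_a$ be the nodes of the hubs and $w_{ab}$ the weights of their edges, and put $\omega_{ab}=w_{ab}/|y_a-y_b|$. Put $\psi_e(\ell)=\ell+\frac\lambda2(\ell-\ell_e)^2$. For positions $x_a\in\Sph^{n+1}$ of the nodes define
\[
\mathcal E_\sigma=\sum_{\text{hub edges}}\frac{\omega_{ab}}{2\sigma}\dist(x_a,x_b)^2+\sum_{\text{cables}}\frac{w_e}{k_e}\psi_e\big(\dist(x_a,x_b)\big).
\]
When each hub is collapsed to a point, this reduces to $\mathcal E_0=\sum w_e\psi_e(\ell_e(X))$. The Hessian of $\mathcal E_0$ at $\Gamma$ is $Q+\lambda\sum w_e\,\dif\ell_e^2$. By stability it is positive definite on $\cX/\cK$ for a large fixed $\lambda$. So the $SO(n+2)$-orbit of $\Gamma$ is a strict local minimum of $\mathcal E_0$.

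Minimize $\mathcal E_\sigma$ over a small closed invariant neighbourhood of this orbit. The minimum is at most $\mathcal E_0(\Gamma)$, so the hubs collapse as $\sigma\to0$ and the minimizers approach the orbit. They are therefore critical points, and after rotations they converge to $\Gamma$.

Give each hub edge the weight $\omega_{ab}\dist(x_a,x_b)/\sigma$, and each cable the weight $\psi_e'w_e/k_e$, which tends to $w_e/k_e$. The Euler--Lagrange equations say that these weights balance. At the node $a$ they read
\[
\sum_b\omega_{ab}\frac{x_b-x_a+O(|x_b-x_a|^2)}{\sigma}+\sum_{\text{rays at }a}\frac{w_e}{k_e}T_{e,v}=o(1).
\]
The weighted Laplacian of a connected graph is invertible modulo constants. Hence each hub has diameter $O(\sigma)$. Since the $y_a$ solve the limiting equation, $(x_b-x_a)/\sigma\to y_b-y_a$. This gives balanced nets $\Gamma_\sigma$ with positive weights and with the stated angles.

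At scale $\sigma$ near a vertex, $\Gamma_\sigma$ converges to the embedded hub. Beyond this scale, cables belonging to different edges of $\Gamma$ are disjoint, because $\Gamma$ is embedded. Two cables belonging to the same edge have transverse separation
\[
\sigma\Big(\frac{\sin(\ell_e-s)\,\mathbf a+\sin s\;\mathbf b}{\sin\ell_e}+o(1)\Big),\qquad0\le s\le\ell_e,
\]
where $\mathbf a$ and $\mathbf b$ are the differences of their offsets at the two ends. These are non-zero, and $\langle\mathbf a,\mathbf b\rangle\ge0$ by the matching. Thus $\Gamma_\sigma$ is embedded.

Suppose that $\Gamma_\sigma$ is not stable along a sequence $\sigma\to0$. Then it has unit flexes $X^\sigma$, orthogonal to the rotations, on which its form $Q$ is non-positive. On flexes this form equals the Hessian of $\mathcal E_\sigma$. A hub edge contributes at least $c|X_a^\sigma-X_b^\sigma|^2/\sigma-C\sigma$ to the Hessian, and the cables contribute a bounded amount. So a subsequence of $X^\sigma$ converges to a field $X$ that is constant on each hub. This $X$ is a flex of $\Gamma$ with $Q(X,X)\le0$. It is non-zero and orthogonal to the rotations, with each vertex counted once for each node of its hub. This contradicts the stability of $\Gamma$.
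\end{proof}

\subsection{Opening the Angles}

At a vertex with three edges, a small angle is removed by dividing the edges into many parallel cables.

\begin{lemma}\label{lem:chew}
Let $v$ be a balanced vertex with three edges, and let $k_e=\lfloor\Lambda w_e\rfloor$. For all sufficiently large $\Lambda$ there is a hub at $v$ all of whose angles exceed $\pi/3$.
\end{lemma}

\begin{proof}
The three vectors $T_{e,v}$ are coplanar and pairwise non-parallel. Let $\mathcal T$ be the triangle in their plane with outward normals $T_{e,v}$ and side lengths $\Lambda w_e$. Divide its sides into $k_e$ equal \emph{segments}, whose lengths lie in $[1,1+O(1/\Lambda)]$. Starting with the endpoints of the segments, add interior points of $\mathcal T$, each at distance at least $1$ from all previous points, until no more can be added. Every point of $\mathcal T$ is then at distance less than $1$ from the resulting set $\mathcal P$.

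Call two points of $\mathcal P$ \emph{close} if their distance is less than $1$. Such points lie on two different sides. Suppose that they are the $k$th and $l$th points, $A_k$ and $B_l$, from the corner $O$ common to those sides, with $k,l\ge1$. The angle $\theta$ at $O$ is then less than $\pi/3$, and $k,l$ are bounded independently of $\Lambda$. As $\Lambda\to\infty$,
\[
|A_k-B_l|^2\to(k-l)^2+2kl(1-\cos\theta).
\]
So $k=l$ for large $\Lambda$. The line $A_kB_k$ then meets both sides at angles $\frac\pi2\pm\frac\theta2+o(1)$, which are less than $2\pi/3$.

Next, the closed disc having a segment as diameter contains no point of $\mathcal P$ other than the endpoints of that segment. Any such point would be close to an endpoint, so only boundedly many cases near the corners have to be considered. In the limit $\Lambda\to\infty$, the disc on $A_{k-1}A_k$ meets the circles of integer radius about $O$ only at $A_{k-1}$ and $A_k$. It therefore contains no $B_l$ with $l\ge1$, and this remains true for large $\Lambda$.

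Perturb the values of $|x|^2/2$ on $\mathcal P$ slightly and generically, and let $\psi$ be their lower convex envelope. The domains on which $\psi$ is affine form a Delaunay triangulation of $\mathcal T$ with vertex set $\mathcal P$. That is, no open circumdisc contains a point of $\mathcal P$.

Every circumcentre lies in $\mathcal T$. Otherwise the line from an interior point of the triangle to its circumcentre leaves $\mathcal T$ through some segment. The chord that the circumdisc cuts from that side of $\mathcal T$ lies within this segment, and the centre lies beyond it. So the part of the closed circumdisc in $\mathcal T$ lies in the disc having the segment as diameter. This is impossible, since that part contains a vertex not on the segment. It follows that all circumradii are less than $1$.

Suppose that a triangle has an angle of at least $2\pi/3$. Its smallest angle is at most $\pi/6$, so its shortest side has length less than $1$ and is one of the $A_kB_k$. The large angle is at an end of this side. But the triangle lies in $\mathcal T$, so its angles at $A_k$ and $B_k$ are less than $2\pi/3$. Thus all angles of the triangulation are less than $2\pi/3$.

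The hub is the reciprocal diagram. Its nodes are the gradients of $\psi$ on the triangles. Nodes of adjacent triangles are joined by an edge, and each boundary segment gives a ray in the direction of its outward normal. These edges and rays are the subdifferentials of $\psi$ along the sides of the triangles. They form the one-skeleton of a polyhedral subdivision of the plane, and so are embedded. At each node they point along the outward normals of the corresponding triangle. Give each the weight $\Lambda^{-1}$ times the length of the corresponding side. Then every node is balanced, and the rays have weights $w_e/k_e$. The angles of the hub are the supplements of the angles of the triangulation.
\end{proof}

\subsection{Conclusion of the Proof of Main Theorem 1}

Begin with a net from Proposition \ref{prop:thick}. It is stable because $\cF=\cK$.

Suppose that some vertex has valence at least four. Choose two of its edges making the smallest angle, and let $\mathbf a,\mathbf b$ be their weighted tangent vectors. No other tangent vector at this vertex lies in the closed convex cone spanned by $\mathbf a$ and $\mathbf b$. Form a hub with two nodes $0$ and $\mathbf a+\mathbf b$, joined by an edge of weight $|\mathbf a+\mathbf b|$. Attach the two chosen rays at $\mathbf a+\mathbf b$ and the other rays at $0$. Apply Lemma \ref{lem:hub} with all $k_e=1$ and with one-node hubs at the other vertices. This lowers the valence by one and creates a vertex of valence three. After finitely many such steps, every vertex has valence three.

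Now apply Lemma \ref{lem:hub} once more, with the hubs of Lemma \ref{lem:chew} for one common large $\Lambda$. The result is an embedded stable net, as close to the original net as desired, whose angles all exceed $\pi/3$. Main Theorem \ref{main2}(b) gives, for all large $H$, connected embedded hypersurfaces of mean curvature $H$ converging to this net.

If compact sets converge to a set with trivial stabilizer in $O(n+2)$, then their stabilizers eventually lie in any given neighbourhood of the identity. They are then trivial, because $O(n+2)$ has no small subgroups. So the nets and hypersurfaces just constructed can be taken without symmetries.

Hence for each integer $j$ there is $H_j$ such that the required hypersurfaces exist within distance $1/j$ of $K$ for all $H\ge H_j$. Take $H_j$ increasing to infinity, and use the $j$th family for $H_j\le H<H_{j+1}$. \hfill\qedsymbol

\section{Applications of the Balancing Formula}\label{sec:appl}

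\subsection{Embedded Examples of Fixed Topology Without Symmetries}

\begin{cor}
For every sufficiently large $H$, there is an embedded hypersurface of constant mean curvature $H$ in $\Sph^{n+1}$ that has no symmetries and bounds a handlebody with $\frac12(n+1)(n+2)$ one-handles. In $\Sph^3$ it has genus six.
\end{cor}

\begin{proof}
Take $n+3$ points $p_i$ near the vertices of a regular simplex, with distinct mutual distances, and join every pair. There are $c_i>0$ with $\sum c_ip_i=0$, and the weights $c_ic_j\sin\ell_{ij}$ balance this net. The argument for \eqref{eq:cluster} shows that $\cF=\cK$. The net is embedded, it has no symmetries, and its angles are close to $\arccos(-1/(n+1))$. Now apply Main Theorem \ref{main2}(b) and the argument about stabilizers above.
\end{proof}

\subsection{A Balanced Configuration That Cannot Be Glued}

This section proves Main Theorem \ref{main3}. Let the circles meet at $\pm p$, with unit tangents $T_1,T_2\in p^\perp$ and weights $w_1,w_2$. The four half-circles leave $p$ in the directions $T\in\{\pm T_1,\pm T_2\}$; denote their weights by $w_T$. The half-circle leaving $p$ in the direction $T$ also leaves $-p$ in the direction $T$.

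Suppose that a sequence is glued along this net, and write $f=f_k$. Pass to a subsequence along which $\alpha_k$ converges. Only the two pieces belonging to $\pm p$ will be examined. Let $F_T$ and $F_T'$ be the fluxes out of them along the half-circle $T$. Applying \eqref{eq:kks} to the part of the hypersurface between the two waists gives
\begin{equation}\label{eq:conserve}
F_T+F_T'=0.
\end{equation}

\paragraph{Step 1. The shape of a vertex piece.}
Regard the graphing function $u$ of the piece at $p$, in the dilated metric, as a function on the unit sphere $\Sph^n\subseteq p^\perp$. Fix a non-zero smooth $\zeta\ge0$ vanishing near the four points $T$. By the implicit function theorem, the centre $x$ can be moved by $o(1)$ so that $\int\zeta u\lambda=0$ for all linear functions $\lambda$. This preserves (G1)--(G3).

Given $\eta>0$, fix a large $\Lambda$. By (G1), $|\nabla^2u|\le C_\Lambda/\eps$ on annuli of width comparable to $\Lambda\eps$ around the removed discs. So $u$ extends across the discs with $\|u\|_{C^1}\le\eta$ and with $|\nabla^2u|\le C_\Lambda/\eps$ there. The CMC equation is in divergence form, and its linearization is a multiple of $L=\Delta_{\Sph^n}+n$. Hence
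\[
Lu=\mathrm{div}\,Z_1+Z_0+Z_*,\qquad|Z_1|+|Z_0|\le C\eta(|u|+|\nabla u|),\qquad\|Z_*\|_{L^1}\le C_\Lambda f,
\]
where $Z_*$ is supported near the discs.

For $1<q<n/(n-1)$ one has $L^1\subseteq W^{-1,q}$, and the normalization of $u$ gives $\|u\|_{W^{1,q}}\le C\|Lu\|_{W^{-1,q}}$. If $\eta$ is small, then $\|u\|_{W^{1,q}}\le C_\Lambda f$. By elliptic regularity, a subsequence of $u/f$ converges smoothly away from the four points to some $U\in W^{1,q}$ with $LU=0$ there. Since $\nabla U$ is integrable, $LU=\sum c_T\delta_T$ for some constants $c_T$.

\paragraph{Step 2. Forces and torques.}
Near $T$ write $U=c_TG+V_T$, where $G$ is radial about $T$ with $LG=\delta_T$, and $V_T$ is smooth with $LV_T=0$. The flux $F_T$ can be computed on the boundary of a small fixed cap $B$ about $T$. By \eqref{eq:kks}, it is a fixed multiple of $\alpha\int(H-h)\langle\nu,Y\rangle$ over the graph of any smooth extension of $u|_{\Sph^n\setminus B}$ across $B$. Choose extensions which, when divided by $f$, converge to $\hat U=c_T\hat G+V_T$. Here $\hat G$ is smooth, radial, and equal to $G$ near $\partial B$.

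To first order in $f$, this integral is a non-zero multiple of $\int_BL\hat U\cdot\lambda_{Y(x)}=c_T\langle Y(x),T\rangle$. On the other hand, computing on the waist with (G1) and (G3) gives
\begin{equation}\label{eq:force}
F_T(Y)=fw_T\langle Yp,T\rangle+o(f)|Y|.
\end{equation}
Thus $c_T=cw_T$, where $c\ne0$ depends only on $n$ and $\lim\alpha_k$.

Now let $Y$ be rotations fixing the centre $x$ and converging to a rotation $Y_\infty$ of $p^\perp$. On the graph of a function $\hat u$, one has $\langle\nu,Y\rangle\,\dif A=-(Y\hat u)\sn^n(1+\hat u)\,\dif\vartheta$. The flux is therefore of second order, and
\begin{equation}\label{eq:torque}
\frac{F_T(Y)}{\alpha f^2}\to c'\int_BL\hat U\cdot Y_\infty\hat U=c'c\,w_T\,(Y_\infty V_T)(T),
\end{equation}
where $c'\neq0$ also depends only on $n$ and $\lim\alpha_k$. In the last equality, $\int L\hat G\cdot Y_\infty\hat G$ vanishes by symmetry, and Green's identity is applied to $Y_\infty V_T$, which is annihilated by $L$.

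Let $\mathcal G$ be the even solution of $L\mathcal G=\delta_{T_1}+\delta_{-T_1}$. It is a function of the angle $s$ from $T_1$, and $\mathcal G'(\pi/2)=0$. Both $\mathcal G'$ and $\sin s$ solve the equation obtained by differentiating the radial form of $L\mathcal G=0$. Their Wronskian shows that $(\mathcal G'/\sin s)'$ is a non-zero multiple of $(\sin s)^{-n-1}$. Hence $\mathcal G'(\theta)\ne0$. For some linear function $\lambda$,
\[
U=c\,w_1\mathcal G(\angle(\cdot,T_1))+c\,w_2\mathcal G(\angle(\cdot,T_2))+\lambda.
\]
Let $Y_\infty$ be the unit speed rotation turning $T_1$ towards $T_2$. Then $(Y_\infty V_T)(T)=-cw_2\mathcal G'(\theta)+(Y_\infty\lambda)(T)$ for $T=\pm T_1$. As $Y_\infty\lambda$ is odd,
\begin{equation}\label{eq:pair}
\frac{F_{T_1}(Y)+F_{-T_1}(Y)}{\alpha f^2}\to-2c'c^2w_1w_2\,\mathcal G'(\theta)\ne0.
\end{equation}
Steps 1 and 2 apply equally to the piece at $-p$, with centre $x'$. The directions and weights there are the same, and $Y_\infty$ acts on them in the same way. So \eqref{eq:pair} holds there with the same limit.

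\paragraph{Step 3. The contradiction.}
Put $z=x+x'$, so that $z\to0$ and $\langle z,p\rangle=o(|z|)$. Given $Y$ as in Step 2, conjugate it by a rotation that is within $C|z|$ of the identity and takes $x$ to $-x'$. This gives $Y'$ with $Y'x'=0$ and $|Y'-Y|\le C|z|$. Moreover $(Y'-Y)x=Y'z$. By \eqref{eq:conserve} and \eqref{eq:force},
\begin{equation}\label{eq:compare}
F_T(Y)+F_T'(Y')=-F_T(Y'-Y)=-fw_T\langle Y_\infty z,T\rangle+o(f|z|).
\end{equation}
The left side is $O(\alpha f^2)$ by \eqref{eq:torque}. As $Y_\infty$ and $T$ vary, the vectors $Y_\infty T$ span $p^\perp$. Hence $|z|=O(\alpha f)$.

Finally, take $Y_\infty$ as in \eqref{eq:pair}, and add the equations \eqref{eq:compare} for $T=T_1$ and $T=-T_1$. The leading terms on the right cancel, so the sum is $o(\alpha f^2)$. By \eqref{eq:pair} at both vertices, the sum on the left is asymptotic to a non-zero multiple of $\alpha f^2$. This contradiction proves Main Theorem \ref{main3}. \hfill\qedsymbol

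\begin{thebibliography}{99}

\bibitem{ampw} W.~Ao, M.~Musso, F.~Pacard and J.~Wei, \emph{Solutions without any symmetry for semilinear elliptic problems}, arXiv:1401.0271.

\bibitem{bmms} G.~Bouchitt\'e, O.~Mattei, G.~W. Milton and P.~Seppecher, \emph{On the forces that cable webs under tension can support and how to design cable webs to channel stresses}, arXiv:1810.12421.

\bibitem{bk} C.~Breiner and N.~Kapouleas, \emph{Complete constant mean curvature hypersurfaces in Euclidean space of dimension four or higher}, arXiv:1707.04008.

\bibitem{but} A.~Butscher, \emph{Constant mean curvature hypersurfaces in $\Sph^{n+1}$ by gluing spherical building blocks}, arXiv preprint, July 2007.

\bibitem{but2} A.~Butscher, \emph{CMC surfaces in Riemannian manifolds condensing to a compact network of curves}, arXiv:0910.4442.

\bibitem{bm} A.~Butscher and R.~Mazzeo, \emph{CMC hypersurfaces condensing to geodesic segments and rays in Riemannian manifolds}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{11} (2012), 653--706.

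\bibitem{chew} L.~P. Chew, \emph{Guaranteed-quality triangular meshes}, Technical Report TR 89-983, Cornell University, 1989.

\bibitem{cw} R.~Connelly and W.~Whiteley, \emph{Second-order rigidity and prestress stability for tensegrity frameworks}, SIAM J. Discrete Math. \textbf{9} (1996), 453--491.

\bibitem{fot} M.~Fukushima, Y.~Oshima and M.~Takeda, \emph{Dirichlet forms and symmetric Markov processes}, second ed., de Gruyter, 2011.

\bibitem{kap} N.~Kapouleas, \emph{Complete constant mean curvature surfaces in Euclidean three-space}, Ann. of Math. (2) \textbf{131} (1990), 239--330.

\bibitem{kap2} N.~Kapouleas, \emph{Minimal surfaces in the round three-sphere by doubling the equatorial two-sphere, I}, J. Differential Geom. \textbf{106} (2017), 393--449.

\bibitem{kks} N.~Korevaar, R.~Kusner and B.~Solomon, \emph{The structure of complete embedded surfaces with constant mean curvature}, J. Differential Geom. \textbf{30} (1989), 465--503.

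\bibitem{mmp} F.~Mahmoudi, R.~Mazzeo and F.~Pacard, \emph{Constant mean curvature hypersurfaces condensing on a submanifold}, Geom. Funct. Anal. \textbf{16} (2006), 924--958.

\bibitem{mp} R.~Mazzeo and F.~Pacard, \emph{Constant mean curvature surfaces with Delaunay ends}, Comm. Anal. Geom. \textbf{9} (2001), 169--237.

\bibitem{rw} B.~Roth and W.~Whiteley, \emph{Tensegrity frameworks}, Trans. Amer. Math. Soc. \textbf{265} (1981), 419--446.

\bibitem{traizet} M.~Traizet, \emph{Opening nodes and the DPW method}, arXiv:1808.01366.

\end{thebibliography}

\end{document}
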